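# Dehn surgery and Casson invariants of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N$ and every knot in a homology sphere, the signed number of irreducible $SU(N)$ representations of $1/n$ surgery is $A_Nn^{N-1}+O(|n|^{N-2})$, where $A_N$ is an explicit polynomial in the Conway coefficients. For the Boden–Herald–Kirk invariant $\tau$ we also prove an exact surgery formula. It contains floor functions coming from finitely many $SU(2)$ representations. These terms do occur: for the figure-eight knot, $\tau$ is $3n^2$ for even $n$ and $3n^2+1$ for odd $n$.

## 1. Introduction

Let $K$ be a knot in an oriented integral homology sphere $Y$. Let $M$ be its exterior and $Y_n$ the result of $1/n$ surgery. Write the Alexander polynomial as
$$\Delta_K(u)=\sum_k c_{2k}(u-2+u^{-1})^k,\qquad c_0=1 .$$
Casson's surgery formula says that the signed number of irreducible $SU(2)$ representations of $\pi_1Y_n$ is $2c_2n$ plus a constant [AM].

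### Previous work

$SU(3)$ Casson invariants were constructed in [BH, BHK1, CLM], and perturbative $SU(N)$ invariants by Bai and Zhang [BZ]. The integer valued invariant $\tau$ of [BHK1] is the signed number of irreducible $SU(3)$ representations plus a correction from $SU(2)$ representations. The correction vanishes for homology spheres $Y'$ satisfying
$$H^1(Y';\mathbb C^2_\alpha)=0\quad\text{for all }\alpha:\pi_1Y'\to SU(2).\tag{$**$}$$

Boden, Herald and Kirk asked for a surgery formula for $\tau$ [BHK1, Problem 3]. Their computations for torus knots gave quadratic polynomials in $n$ with leading coefficient $6c_4+3c_2^2$ [BHK2]. Culler, Daemi and Xie, who constructed surgery exact polygons for admissible bundles, suggested that some $SU(N)$ Casson invariant of $Y_n$ should be a polynomial in $n$ of degree less than $N$ [CDX]. Bai predicted growth of order $n^{N-1}$ [Bai]. To my knowledge, no surgery formula for general knots, exact or asymptotic, was known for any $N\ge3$.

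A separate line of work counts representations of $\pi_1M$ with prescribed longitude in terms of $\Delta_K$. Frohman [Fr] and Frohman–Nicas [FN] treated central longitudes. Boden–Nicas [BN] treated generic longitudes for fibred knots.

### Results

Put $G=SU(N)$ and $r=N-1$. Let $T\subset G$ be the diagonal torus, with Haar measure of mass one. Call $t=\mathrm{diag}(e^{2\pi ia_1},\dots,e^{2\pi ia_N})\in T$, with $a_i\in[0,1)$, *generic* if the $a_i$ are distinct and no proper nonempty subset of them has an integer sum.

For an ordered partition $(I_1,\dots,I_k)$ of $\{1,\dots,N\}$, put $N_j=|I_j|$ and $s_j=\sum_{i\in I_1\cup\dots\cup I_j}a_i$. Let $\mathrm{inv}$ be the number of pairs $(i,i')$ with $a_i>a_{i'}$ and $i$ in an earlier block than $i'$. For a symmetric Laurent polynomial $\Delta$, set
$$e=\mathrm{inv}+s_k(N-N_k)-\sum_{j<k}(N_j+N_{j+1})\lfloor s_j\rfloor,\qquad
\mathcal Z_b=\frac{u^{b^2}\Delta(u)\Delta(u^3)\cdots\Delta(u^{2b-1})}{(1-u^2)^b\prod_{j=1}^{b-1}(1-u^{2j})},$$
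$$P_N(t;\Delta)=\lim_{u\to1}\ \frac{1-u^2}{\Delta(u)}\sum_{(I_1,\dots,I_k)}\frac{(-1)^{k-1}u^{2e}\,\mathcal Z_{N_1}\cdots\mathcal Z_{N_k}}{\prod_{j<k}\bigl(1-u^{2(N_j+N_{j+1})}\bigr)}.\tag{1}$$
The limit exists (§4). It is locally constant in $t$ and homogeneous of degree $r$ in $\Delta$.

In §2 we define an integer valued invariant $\lambda_N$ of oriented homology spheres. When the irreducible characters form a compact set, it is the usual intersection number of character varieties. In particular $\lambda_2$ is twice Casson's invariant.

**Theorem A.** *For every $N\ge2$ and every knot $K$ in a homology sphere,*
$$\lambda_N(Y_n)=A_N(K)\,n^{N-1}+O(|n|^{N-2}),\qquad A_N(K)=\frac1{(N-1)!}\int_TP_N(t;\Delta_K)\,dt .$$
*Moreover $A_N$ equals $\binom{2N-2}{N-1}c_{2N-2}$ plus a rational polynomial in $c_2,\dots,c_{2N-4}$ without constant term. In particular $A_2=2c_2$ and $A_3=6c_4+3c_2^2$.*

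Thus the invariants $\lambda_N(Y_n)$ determine the whole Alexander polynomial. The same asymptotic formula holds for the uncorrected count of perturbed irreducible representations; see (5).

**Theorem B.** *For every knot in a homology sphere, $\tau(Y_n)=(6c_4+3c_2^2)n^2+O(|n|)$.*

**Theorem C.** *Let $K\subset S^3$. There are finitely many irreducible representations $\alpha_j:\pi_1M\to SU(2)$ with $H^1(M;\mathbb C^2_{\alpha_j})\ne0$, and constants $B,C,w_j\in\frac16\mathbb Z$, such that*
$$\tau(Y_n)=(6c_4+3c_2^2)n^2+Bn+C+\sum_jw_j\lfloor\xi_j+n\eta_j\rfloor$$
*for every $n$ for which $Y_n$ satisfies $(**)$. Here $e^{2\pi i\xi_j}$ and $e^{2\pi i\eta_j}$ are the eigenvalues of the meridian and longitude under $\alpha_j$ on a common eigenvector.*

If $H^1(M;\mathbb C^2_\alpha)=0$ for all irreducible $\alpha$, it follows that $\tau(Y_n)$ is exactly a quadratic polynomial. In general it is not.

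**Corollary D.** *For the figure-eight knot, $\tau(Y_n)=3n^2+\frac12(1-(-1)^n)$ for all $n$.*

All these manifolds satisfy $(**)$. So the relation suggested in [CDX] fails for every $SU(3)$ invariant that equals the signed count of irreducibles under $(**)$.

**Corollary E.** *Let $K\subset S^3$ have $A_N(K)\ne0$. There is $c>0$ such that, for all large $|n|$, the group $\pi_1Y_n$ has at least $c|n|^{N-1}$ conjugacy classes of homomorphisms to $SU(N)$ with dense image. Every knot with $\Delta_K\neq1$ satisfies the hypothesis for some $N$.*

The constants in Theorem C are constructed as intersection multiplicities; I do not evaluate them in closed form for general $K$. For $N\geq4$ the formula is only asymptotic. The invariants of [BH, BZ], which include Chern–Simons corrections, are not treated.

The idea is that the surgery equation is linear in logarithmic coordinates on $T\times T$. Counting its solutions is therefore a lattice point problem. O-minimality bounds the error uniformly, without any analysis of bifurcations. The main term is the average degree of the longitude map, which we compute for all knots.

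Throughout, *definable* refers to the o-minimal structure $\mathbb R_{\rm an}$. We use curve selection, monotonicity, and the fact that the members of a definable family have boundedly many components and finitely many triangulation types [vdD]. Quotients by compact groups are realized by invariant polynomials.

## 2. The invariants $\lambda_N$

Let $Y=H_1\cup_\Sigma H_2$ be a Heegaard splitting of genus $h\ge2$. Put $\mathcal X=\mathrm{Hom}(\pi_1(\Sigma\setminus\text{disc}),G)=G^{2h}$, and let $b:\mathcal X\to G$ be the boundary holonomy. Near $b^{-1}(1)$ there is an invariant analytic symplectic form $\omega$ with moment map $\log b$ [Jef]. The submanifolds $Q_i=\mathrm{Hom}(\pi_1H_i,G)$ are Lagrangian.

A star denotes the irreducible part. Put
$$R^*=b^{-1}(1)^*/G,\qquad L_i=Q_i^*/G,\qquad Z=L_1\cap L_2.$$

**Signs.** At a point of $Q_1\cap Q_2$ consider $\delta:TQ_1\to T\mathcal X/TQ_2$. It is invertible at the trivial representation. Choose orientations that make its determinant positive there.

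At a transverse point $[\rho]\in Z$, the kernel of $\delta$ is $\mathfrak g\cdot\rho$, and $db$ identifies the cokernel with $\mathfrak g$. Choose a linear map $\kappa$ that vanishes on a complement of the kernel and satisfies $db\,\kappa(v\cdot\rho)=v$. Set
$$\epsilon(\rho)=\operatorname{sign}\det(\delta+\kappa).$$
This is the intersection sign for suitable orientations of $L_1,L_2,R^*$, which we use from now on. Reversing the boundary loop multiplies it by $(-1)^r$; the convention is fixed in §3.

**Noncompactness.** Call an invariant real polynomial $\varphi$ on $Q_1$ a *rug function* if, on $Q_1\cap Q_2$, it is nonnegative and vanishes exactly at the reducibles. An example is the determinant of the operator $\sum_w\langle\rho(w),\cdot\rangle\rho(w)$ on $N\times N$ matrices, where $w$ runs over words of length at most $N^2$. By Burnside's theorem, this example has the stated properties on all of $Q_1$.

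A *$\varphi$-deformation* is a smooth deformation $e_\varepsilon$ of the inclusion $L_1\to R^*$, defined near $Z$, with $\omega(\partial_\varepsilon e|_{\varepsilon=0},\cdot)=d\varphi$ on $TL_1$. The Hamiltonian flow of an invariant extension of $\varphi$ to $\mathcal X$ gives one.

**Proposition 2.1.** *For every sufficiently large relatively compact open set $U\subset L_1$, the intersection number $e_\varepsilon|_U\cdot L_2$ is defined for all small $\varepsilon>0$. It depends only on the oriented manifold $Y$.*

We call this number $\lambda_N(Y)$. The proof adapts Durfee's comparison of rug functions [Du].

*Proof.* Take two rug functions and put $\varphi_s=(1-s)\varphi_0+s\varphi_1$. Let $\Lambda$ be the set of $z\in Z$ for which there are $s\in[0,1]$, sequences $x_k\in L_1$ and $y_k\in L_2$ tending to $z$, and $\varepsilon_k\downarrow0$, such that
$$(y_k-x_k)/\varepsilon_k\to v,\qquad \omega(v,\cdot)=d\varphi_s\ \text{ on }T_zL_1 .$$
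The set $\Lambda$ is definable. We claim that it is relatively compact in $Z$.

If not, curve selection gives a definable arc $\gamma$ in $\Lambda$ issuing from a reducible character. Near that end, both $\varphi_0\circ\gamma$ and $\varphi_1\circ\gamma$ have positive derivative.

Near an interior point of this part of $\gamma$, choose analytic Darboux coordinates in which $L_1$ is the zero section and $L_2$ is the graph of $df$. Then $f$ is constant on $\gamma$. Each covector $\omega(v,\cdot)$ above is a limit of multiples of $df$ at nearby points. Since $f$ admits a Thom $a_f$ stratification [Loi], such limits annihilate $\gamma'$ at a general point of $\gamma$. This contradicts $d\varphi_s(\gamma')>0$ and proves the claim.

Now let $U\supset\overline\Lambda$. Interpolate between a $\varphi_0$-deformation and a $\varphi_1$-deformation by $\varphi_s$-deformations. Any limit in $\overline U$ of their intersections with $L_2$, as $\varepsilon\to0$, lies in $\Lambda$. So for small $\varepsilon$ there are no intersections on $\partial U$, for any $s$. The intersection number is therefore defined, and independent of $U$, $\varphi$ and $e$.

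Under stabilization $Q_1$ becomes $Q_1\times G$. Pull $\varphi$ back and use $e_\varepsilon\times\mathrm{id}$, with $e_\varepsilon$ the Hamiltonian flow. This is a $\varphi$-deformation, because on the locus where the new meridian of $H_1$ has trivial holonomy, the symplectic form is pulled back from $\Sigma$. The intersections are unchanged. The map $\delta$ acquires the same invertible summand at each of them and at the trivial representation, so the signs are unchanged. The Reidemeister–Singer theorem finishes the proof. ∎

## 3. Representations of the knot exterior

### Casson's model

Choose a Seifert surface $F$ of genus $g\geq2$ whose complement is a handlebody $H$ [AM]. Then $\Sigma=\partial H=F_+\cup F_-$. Put $X=\mathrm{Hom}(\pi_1F,G)$ and $Q=\mathrm{Hom}(\pi_1H,G)$. Let $\partial:X\to G$ be the boundary holonomy, which is a submersion on $X^*$, and let $i_\pm:Q\to X$ be the restrictions. Then
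$$\mathrm{Hom}(\pi_1\Sigma,G)=\{(x,y):\partial x=\partial y\},$$
$$\mathrm{Hom}(\pi_1M,G)=\{(q,m):i_-q=m(i_+q)m^{-1}\}.$$
Here $m$ is the holonomy of the meridian, and $l=\partial i_+q$ is that of the longitude.

Label the sides so that $ml^n=1$ is the equation for $Y_n$, and take $b(x,y)=\partial x(\partial y)^{-1}$. This fixes the convention of §2, independently of $K$. The manifold $Y_n$ has a Heegaard splitting with $Q_1=Q$ and
$$Q_2=D_n=\{(x,l^{-n}xl^n):l=\partial x\}.$$

Let $V_\pm:H_1(F)\to H_1(H)$ be induced by the inclusions. Orient $X$ and $Q$ using free bases for which $\det(V_+-V_-)=1$. These orientations satisfy the requirement of §2 for every $n$, and
$$\Delta_K(u)=u^{-g}\det(V_+-uV_-).\tag{2}$$

### Perturbations independent of $n$

Let $f=(f_1,\dots,f_d)$ generate the algebra of invariant real polynomials on $Q$. A *perturbation family* is a family of equivariant Lagrangian embeddings
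$$e_p=(i_+^p,i_-^p):Q\to b^{-1}(1)\subset\mathcal X,$$
analytic in $(p,q)$, where $p$ lies in a small closed ball $\mathbb B\subset\mathbb R^d$ about $0$. We require that $e_0$ is the inclusion and that $\omega(\partial_{p_j}e|_{p=0},\cdot)=df_j$ on $TQ$. Time-one Hamiltonian flows of invariant polynomial extensions of $p\cdot f$ give an example.

An intersection of $e_p(Q)$ with $D_n$ is *nondegenerate* if the tangent spaces meet only along the orbit.

**Lemma 3.1.** *After shrinking $\mathbb B$, the map $\mathbb B\times Q^*/G\to R^*$ is a submersion. For almost every $p$, all intersections of $e_p(Q)$ with all the $D_n$ are nondegenerate.*

*Proof.* In an equivariant Weinstein neighbourhood, $e_p(Q)$ is the graph of $dS_p$, with $S_p$ invariant and $S_p=p\cdot f+O(|p|^2)$. By Schwarz's theorem [Sch], $S_p(q)=\widehat S(p,f(q))$ for a smooth function $\widehat S(p,v)=p\cdot v+O(|p|^2)$.

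For $\mathbb B$ small and each $q$, the map $p\mapsto p'=\partial_v\widehat S(p,f(q))$ is a diffeomorphism onto its image. We have $dS_p(q)=p'\cdot df(q)$.

Let $V=V_0\oplus V_1$ be the slice at $q$, with $V_0$ the part fixed by the stabilizer. The covectors $p'\cdot df(q)$ fill out $V_0^*$. So on each orbit type the family is a submersion to the corresponding stratum of the symplectic quotient. This proves the first claim. By Sard's theorem it also gives nondegeneracy in the $V_0$ directions for almost every $p$.

On each orbit type, the pairs consisting of a parameter and an intersection orbit form a $d$-manifold. It is fibred by open subsets of the affine spaces on which $q$ and $p'\cdot df(q)$ are fixed. Since $df$ vanishes on $V_1$, the Hessian of $S_p$ on $V_1$ is $p'\cdot\operatorname{Hess}f$.

Apply Schwarz's theorem to an invariant function equal near $q$ to the squared norm of the $V_1$ component. This gives $p''$ with $p''\cdot df(q)=0$ and $p''\cdot\operatorname{Hess}f$ positive definite on $V_1$. Along a line $p'+sp''$, the graph of the Hessian is transverse to any fixed Lagrangian for large $s$, hence for all but finitely many $s$. So the pairs that are degenerate in the $V_1$ directions have measure zero in the $d$-manifold. Their image in $\mathbb B$ has measure zero too. ∎

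Define
$$\mathcal C_p=\{(q,m)\in Q\times T:\ x=i_+^pq\text{ is irreducible},\ l=\partial x\in T,\ i_-^pq=mxm^{-1}\}/T .$$
This is the fibre product over $R^*$ of $Q^*/G$ with the manifold
$$\mathcal P=\{(x,m)\in X^*\times T:\partial x\in T\}/T.$$

Call $p$ *generic* if:

- this fibre product is transverse;
- all intersections of $e_p(Q)$ with all $D_n$ are nondegenerate;
- $l$ has distinct eigenvalues at each irreducible intersection.

Almost every $p$ is generic, by Lemma 3.1 and because $\partial$ is a submersion on $X^*$. For generic $p$, the space $\mathcal C_p$ is an $r$-manifold. Let $\nu(n,p)$ be the signed number of irreducible orbits in $e_p(Q)\cap D_n$.

### Two degrees

Write $\mathfrak g=\mathfrak n\oplus\mathfrak t$. Near an irreducible point whose boundary holonomy is a regular element of $T$, choose positive coordinates $(\zeta,\theta,w,a)$ on $X$, with $\zeta\in\mathfrak n$ and $\theta,a\in\mathfrak t$, such that
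$$x=\mathrm{Ad}(e^\zeta e^\theta)\sigma(w,a),\qquad \partial\sigma(w,a)=e^a .$$

For generic $t$, every point of $\partial^{-1}(t)$ is irreducible, since $\partial x$ has determinant one on each invariant subspace. Hence $R_t=\partial^{-1}(t)/T$ is a closed manifold, oriented by $w$.

If $t$ is also a regular value of $\partial i_+$, then $Q_t=(\partial i_+)^{-1}(t)/T$ is a closed manifold of the same dimension, oriented by the same rule. Let $I(H,t)$ be the coincidence number of $i_+,i_-:Q_t\to R_t$. Its local signs are $\operatorname{sign}\det(dw_+-dw_-)$.

**Lemma 3.2.** *For generic $p$, the manifold $\mathcal C_p$ has an orientation with the following properties.*

1. *For every $n$, each irreducible orbit $[\rho]$ of $e_p(Q)\cap D_n$ gives $N!$ points of $(ml^n)^{-1}(1)$. These are regular points of $ml^n$, of local degree $\epsilon(\rho)$.*
2. *The degree of $l:\mathcal C_p\to T$ over almost every $t$ is $N\,I(H,t)$.*

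*Proof.* Orient $\mathcal C_p$ as a fibre product. Where $l$ is regular, write nearby points of $R^*$ as
$$\bigl(\sigma(w_+,a),\ \mathrm{Ad}(e^\theta)\sigma(w_-,a)\bigr).$$
Then $\mathcal P$ is given by $w_+=w_-$, with $m=e^\theta$ and $l=e^a$.

We have $\det(1-\mathrm{Ad}\,l)|_{\mathfrak n}>0$ in every Weyl chamber. So these coordinates induce the preimage and quotient orientations of $R^*$ and $\mathcal P$, up to signs depending only on dimensions. Orient $Q^*/G$ by $TQ=\mathfrak n\oplus\mathfrak t\oplus T(Q^*/G)$. After one global choice of sign, the local degree of a map $\psi$ from $\mathcal C_p$ to $\mathfrak t$ is the sign of $\det(dw_+-dw_-,d\psi)$ on $T(Q^*/G)$.

For (1), the $N!$ points are the orderings of the eigenvalues of $l$. The diffeomorphism $(x,y)\mapsto(x,\mathrm{Ad}(\partial y)^ny)$ preserves $b$ and carries $D_n$ to the diagonal. In our coordinates on $X$, the restriction of $\delta$ to $T(Q^*/G)$ is then
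$$(0,\ -d\theta-n\,da,\ dw_+-dw_-,\ 0).$$
Take $\kappa$ to be $(1-\mathrm{Ad}\,l)^{-1}$ on $\mathfrak n$, and the identity from $\mathfrak t$ to the last coordinate block. Exchanging the two blocks of size $r$ cancels the minus sign. Thus
$$\epsilon(\rho)=\operatorname{sign}\det(dw_+-dw_-,\ d\theta+n\,da),$$
which is the local degree of $ml^n$.

For (2), the sign of $\det(dw_+-dw_-,da)$ is the coincidence sign for $i_\pm^p$. Each coincidence determines $m$ up to the centre of $G$, which has order $N$. No reducible lies over a generic $t$, so a path from $p$ to $0$ gives a compact cobordism identifying the coincidence number with $I(H,t)$. ∎

## 4. The degree of the longitude

The number $I(H,t)$ makes sense for any handlebody $H$ bounded by $F_+\cup F_-$, with a free basis of $\pi_1H$. Define $\Delta_H$ by the right side of (2).

**Proposition 4.1.** *For almost every $t$, $I(H,t)=P_N(t;\Delta_H)$.*

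The fibred case is due to Frohman and Boden–Nicas [Fr, BN]. Step 2 is in the spirit of [FN].

*Proof. Step 1: traces on $H^*(R_t;\mathbb Q)$.* By [MS], $R_t$ is the moduli space of stable parabolic bundles with fixed determinant on the capped surface $\widehat F$, with a full flag and weights $a_i$ at one point. By [BR], its rational cohomology is generated by

- the Chern classes of the torus bundle $\partial^{-1}(t)\to R_t$, and
- the Künneth components of the characteristic classes of the universal projective bundle on $R_t\times\widehat F$.

Diffeomorphisms of $F$ fixing its boundary fix the even generators and act on the odd ones through $H_1(F)$. The ideal of relations is thus invariant under $Sp(2g,\mathbb Z)$. By Zariski density, every $\Phi\in Sp(2g,\mathbb Q)$ acts, by an automorphism $\Phi^*$. Its Lefschetz number is
$$L(\Phi^*)=P_N(t;\Delta_\Phi),\qquad \Delta_\Phi(u)=u^{-g}\det(1-u\Phi).\tag{3}$$

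We recall the derivation, to fix the normalization. By density it suffices to treat mapping classes. The parabolic Harder–Narasimhan stratification is equivariantly perfect [AB, Ni]. The resulting recursion holds for the graded traces $\sum(-u)^i\operatorname{tr}(\Phi^*|H^i)$ as well as for Poincaré series [Fr, BN].

The stack of all rank $b$ bundles of a given degree with a full flag has trace series $u^{b^2(g-1)}\mathcal Z_b$. The stratum whose successive quotients have weight sets $I_j$ and degrees $d_j$ has complex codimension
$$c=\mathrm{inv}+\sum_{j<j'}\bigl(N_{j'}d_j-N_jd_{j'}+N_jN_{j'}(g-1)\bigr).$$
The inversion of the recursion [Za, Ho] gives the semistable series as
$$\sum(-1)^{k-1}u^{2c}\prod_ju^{N_j^2(g-1)}\mathcal Z_{N_j}.$$
The sum is over ordered partitions and degrees with $\sum d_j=-s_k$ and $d_1+\dots+d_j>-s_j$ for $j<k$.

In $c$, the partial sum $d_1+\dots+d_j$ has coefficient $N_j+N_{j+1}$. Summing the geometric series gives $u^{N^2(g-1)}$ times the sum in (1). Passing from the stack to $R_t$ divides by $\det(1-u\Phi)/(1-u^2)$. This gives (3).

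Multiples of the $\Delta_\Phi$ are Zariski dense among symmetric Laurent polynomials of degree at most $g$. So the limit in (1) exists for every $\Delta$.

*Step 2: the case $\det V_+\neq0$.* The kernel of $H_1(\Sigma)\to H_1(H)$ is Lagrangian, so $\Phi=V_+^{-1}V_-$ lies in $Sp(2g,\mathbb Q)$.

Attach a 2-handle to $H$ along $\partial F$, obtaining a cobordism $\widehat H$ between two copies of $\widehat F$. The tautological projective bundle on $Q_t\times H$ extends over the handle by the same choice of logarithm of $t$ that extends it over the caps. It restricts on the two ends to the pullbacks by $i_\pm$ of the universal bundle.

Slant products with homologous cycles agree. Therefore $i_-^*=i_+^*\Phi^*$ on the generators, and hence on all of $H^*(R_t)$.

The degree of $i_+:Q_t\to R_t$ equals that of $i_+:G^{2g}\to G^{2g}$. The latter is $(\det V_+)^r$, since $H^*(G;\mathbb Q)$ is exterior on $r$ primitive generators. The Lefschetz coincidence formula and homogeneity give
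$$I(H,t)=(\det V_+)^rL(\Phi^*)=P_N(t;\det V_+\cdot\Delta_\Phi)=P_N(t;\Delta_H).$$

*Step 3: the general case.* Choose standard generators $\alpha_i,\beta_i$, $1\le i\le h=2g$, of $\pi_1\Sigma$ such that the $\alpha_i$ bound discs in $H$. The handlebody group surjects onto the stabilizer of the Lagrangian $\langle\alpha_i\rangle$ in $Sp(2h,\mathbb Z)$ [Bi]. The integral Lagrangian complements of $\langle\alpha_i\rangle$ are Zariski dense among all Lagrangians. So we may assume that $\langle\beta_i\rangle$ is transverse to $H_1(F_+)$.

For $s\in\mathbb Z$, let $H_s$ be the handlebody in which the curves $\alpha_i\beta_i^s$ bound, with free basis $\beta_i$. The matrices $V_\pm(s)$ are affine in $s$. By our choice, the coefficient of $s^h$ in $\det V_+(s)$ is nonzero. Step 2 thus applies for all but finitely many $s$. Since $P_N(t;\Delta_{H_s})$ is a polynomial in $s$, it remains to prove the same for $I(H_s,t)$.

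Map $W=(G/T\times T\times T)^h$ to $\mathrm{Hom}(\pi_1\Sigma,G)$ by
$$\alpha_i\mapsto k_ix_ik_i^{-1},\qquad\beta_i\mapsto k_iy_ik_i^{-1}.$$
For almost every $t$, the locus where $\partial F$ has holonomy $t$, modulo $T$, is a closed oriented manifold $W_t$, and the equations $x_iy_i^s=1$ cut it transversely for all $s$. Their solution set maps to the manifold $Q_t$ of $H_s$ with degree $(N!)^h$, because $G/T\times T\to G$ has degree $N!$. Hence
$$(N!)^hI(H_s,t)=\pm\Bigl\langle (i_+,i_-)^*\mathrm{PD}[\text{diagonal}]\cup\prod_i(x_iy_i^s)^*[dt],\ [W_t]\Bigr\rangle,$$
with a sign independent of $s$. Each class $(x_iy_i^s)^*[dt]$ is a product of $r$ classes affine in $s$. So the right side is a polynomial in $s$. ∎

**Lemma 4.2.** *For $c_0=1$, $P_N$ equals $\frac{(2N-2)!}{(N-1)!}c_{2N-2}$ plus a rational polynomial in $c_2,\dots,c_{2N-4}$ without constant term. Also $P_2=2c_2$ and $P_3=12c_4+6c_2^2$.*

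*Proof.* The expression in (1) is a polynomial in the $\Delta(u^{2j-1})$, whose coefficients have poles of order at most $2N-2$ at $u=1$. Give $c_{2k}$ weight $2k$. Only monomials of weight at most $2N-2$ survive in the limit. The constant term is zero by Proposition 4.1 for the unknot.

Put $z_j=u^{2j-1}-2+u^{1-2j}$. For $\Delta=1+\varepsilon D(z_1)$, the term linear in $\varepsilon$ has the form $\sum_{j=1}^Nv_j(u)D(z_j)$. Rewrite it with divided differences as $\sum_jv_j'(u)D[z_1,\dots,z_j]$. Taking $D=1,z,z^2,\dots$ in turn shows that each $v_j'$ is regular at $u=1$. The coefficient of $c_{2N-2}$ is therefore
$$v_N'(1)=\lim_{u\to1} v_N\prod_{j<N}(z_N-z_j).$$
Only the one-block partition contributes to $v_N$. With $u=e^x$,
$$v_N\sim\frac1{(2x)^{2N-2}(N-1)!},\qquad\prod_{j<N}(z_N-z_j)\sim(2x)^{2N-2}(2N-2)! .$$
This gives the stated coefficient, and $P_2=2c_2$.

For $N=3$ and every generic $t$, writing $\Delta_j=\Delta(u^j)$, the expression in (1) is
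$$\frac{u^7\bigl(u^2\Delta_3\Delta_5-(1+u^2)^2\Delta_1\Delta_3+(1+u^2+u^4)\Delta_1^2\bigr)}{(1+u^2)(1-u^2)^4}.$$
Its limit is $(384c_4+192c_2^2)/32$. ∎

## 5. Counting lattice points

Fix a perturbation family, the explicit rug function $\varphi$ of §2, and a definable set $\Omega\subset T$. For generic $p$ and $\varrho\ge0$, let $\mathcal C'\subset\mathcal C_p$ be the part where $\varphi(q)>\varrho$ and $l\in\Omega$. Write $\deg(\psi;t)$ for the signed number of regular preimages of $t$ under a map $\psi$ on $\mathcal C'$.

**Proposition 5.1.** *There is a constant $C$, independent of $p$, $\varrho$ and $n\neq0$, such that $|\deg(l;t)|\le C$ and*
$$\Bigl|\deg(ml^n;1)-n^r\int_\Omega\deg(l;t)\,dt\Bigr|\le C|n|^{r-1}.$$

*Proof.* Identify $T$ with $\mathbb R^r/\mathbb Z^r$, and lift $m,l$ to definable maps $\tilde m,\tilde l$ into $[0,1)^r$. For *real* $n$ and $c\in\mathbb R^r$, put
$$J(c)=\sum_z\operatorname{sign}\det(dm+n\,dl)_z .$$
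The sum is over the points $z\in\mathcal C'$ with $\tilde m+n\tilde l=c$ at which the determinant is nonzero.

The points of each sign form a definable family with parameters $(p,\varrho,n,c)$. They are isolated, so their number is uniformly bounded. Thus $J$ is a bounded, integer valued, definable function of all the parameters. The same argument bounds $\deg(l;t)$.

The function $J$ is supported in a cube of side $|n|+1$. On each line parallel to an axis it is piecewise constant with boundedly many pieces. So its sum over the integers and its integral along the line differ by a bounded amount. Replace sums by integrals one coordinate at a time, as in Davenport's lemma [Da]. For integer $n$ this gives
$$\deg(ml^n;1)=\sum_{c\in\mathbb Z^r}J(c)=\int_{\mathbb R^r}J(c)\,dc+O(|n|^{r-1}),$$
uniformly in $p$ and $\varrho$. By the area formula,
$$\int_{\mathbb R^r}J(c)\,dc=\int_{\mathcal C'}\det(dm+n\,dl).\tag{4}$$
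The right side converges absolutely, by the bound on the number of regular preimages.

It is a polynomial in $n$ of degree at most $r$. Its values at $n=0,\dots,r$ are uniformly bounded, so its coefficients are too. The coefficient of $n^r$ is $\int_{\mathcal C'}\det dl=\int_\Omega\deg(l;t)\,dt$. ∎

Take $\varrho=0$ and $\Omega=T$. Lemma 3.2 and Proposition 4.1 give
$$\nu(n,p)=A_N(K)n^r+O(|n|^{r-1})\quad\text{uniformly in generic }p.\tag{5}$$

**Proof of Theorem A.** Choose the perturbation family with $f_1=\varphi$, and take $\Omega=T$. Fix $n$. Choose $\varrho>0$ small, then $\varepsilon>0$ small, then a generic $p$ very close to $(\varepsilon,0,\dots,0)$. By Proposition 2.1 with $U=\{\varphi>\varrho\}$, and Lemma 3.2,
$$N!\,\lambda_N(Y_n)=\deg(ml^n;1).$$

Over a compact set of generic $t$, the condition $\varphi>\varrho$ is automatic once $\varrho$ and $p$ are small. Since $\deg(l;t)$ is bounded, its integral tends to $N\int_TP_N\,dt=N!A_N$ as $(\varrho,p)\to0$.

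The constant in Proposition 5.1 does not depend on these choices, so the asymptotic formula follows. The remaining assertions follow from Lemma 4.2, since the chambers of generic $t$ are rational polytopes. ∎

**Proof of Corollary E.** Having dense image is an open condition. Indeed, a closed subgroup of $G$ that is irreducible on $\mathfrak g$ is finite or equal to $G$. By Jordan's theorem, no finite subgroup is irreducible on a fixed irreducible $G$-module of large enough dimension. So density amounts to irreducibility on two fixed modules.

Hence the set $T_0\subset T$ of longitude holonomies of non-dense representations of $\pi_1M$ is closed. It contains no topological generator $t$ of $T$. For if $l=t$, the closure of the image contains $T$, and $m\in T$. The meridian normally generates $\pi_1M$, so this closure is connected. A closed connected subgroup containing $T$ is a full block diagonal subgroup, and there is only one block because $t$ is generic.

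Topological generators are dense. So there is a closed cube $\Omega$ of generic elements, disjoint from $T_0$, on which $P_N$ is a nonzero constant. Apply Proposition 5.1 with $\varrho=0$. Since $J$ is bounded, it is nonzero at a number of lattice points at least proportional to $|n|^r$, for large $|n|$ and every generic $p$.

Let $p\to0$ along a sequence for which this set of lattice points is constant. Each such point $c$ gives in the limit a representation of $\pi_1Y_n$ with $l\in\Omega$ and $\tilde m+n\tilde l=c$, where now $\tilde m,\tilde l\in[0,1]^r$. A conjugacy class accounts for at most $4^rN!$ values of $c$. This proves the bound.

Finally, if $c_{2k}$ is the first nonzero coefficient with $k>0$, then $A_{k+1}\ne0$ by Theorem A. ∎

## 6. Proof of Theorem B

From now on $N=3$. For a small admissible holonomy perturbation $h$ with regular moduli space, [BHK1] defines
$$\tau=\sum_{A\text{ irreducible}}(-1)^{SF(\theta,A)}+\tau'',$$
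where $\theta$ now denotes the trivial connection, and
$$\tau''=\frac14\sum_{A\text{ reducible}}\pm\Bigl(SF_\perp(\widehat A^+,A)+SF_\perp(\widehat A^-,A)+\dim H^1(Y_n;\mathbb C^2_{\widehat A^-})\Bigr).$$
The last sum is over nontrivial reducible perturbed flat connections. The flat connections $\widehat A^\pm$ lie in the component of the $SU(2)$ character variety near $A$. The symbol $SF_\perp$ denotes spectral flow with $\mathbb C^2$ coefficients along paths near that component. It depends only on the endpoints.

### Comparison with the model

Traces of finitely many words generate the invariant polynomials on $Q$ [Pr]. Let the $f_j$ be their real and imaginary parts. Let $h_j$ be the corresponding holonomy perturbations, supported on solid tori inside $H$, and put $h_p=\sum p_jh_j$. We use the following standard facts about perturbations supported in a handlebody [Ta, He, Bai].

- For small $p$, the based perturbed flat connections on $H$ restrict to an invariant Lagrangian close to $Q$. Its first order displacement is a fixed nonzero multiple of $d(p\cdot f)$.
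- Perturbed flat connections on $Y_n$ correspond to the orbits in its intersection with $D_n$. Regularity corresponds to nondegeneracy.
- Spectral flow equals the Maslov index of the two Lagrangians [Bai, Theorem 1.1].

The Lagrangian is constructed by the implicit function theorem in a Coulomb slice, using $H^2(H;\mathfrak g)=0$ and the Bianchi identity. The equation is analytic in $p$ and in the connection, so the Lagrangians form an analytic family. Parametrize them by inverting the nearest point projection to $Q$. After rescaling $p$, this is a perturbation family in the sense of §3. It does not depend on $n$.

The parity of the Maslov index is the sign of $\det\delta$ after a small rotation of one Lagrangian. Because $\log b$ is the moment map, the rotation maps the orbit directions to the cokernel by a definite form. So $(-1)^{SF}=\epsilon(\rho)$ up to a universal sign. That sign is $+$, by (5) and the values $\tau=3n^2\pm n$ for the trefoil [BHK1]. Therefore, for each $n$ and all sufficiently small generic $p$,
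$$\tau(Y_n)=\nu(n,p)+\tau''(Y_n,h_p).\tag{6}$$
By (5), it remains to show that $\tau''$ has $O(|n|)$ terms, each uniformly bounded.

### The number of terms

At a reducible intersection, $l$ is conjugate to $\mathrm{diag}(e^{2\pi i\eta},e^{-2\pi i\eta},1)$ with $\eta\in[0,1)$. For each integer $c$, the intersections with $c\le n\eta<c+1$ form a member of one definable family with parameters $(p,n,c)$. This is because $l^n$ can be computed from the eigenvectors of $l$ and the bounded number $n\eta-c$.

For generic $p$ each such set is a finite union of orbits, and so has boundedly many. At most $|n|+1$ values of $c$ occur.

### The size of the terms

The boundary eigenvalue pairs of $SL_2(\mathbb C)$ representations of $\pi_1M$ lie in an algebraic curve in $(\mathbb C^*)^2$ [CCGLS]. This curve contains the irreducible curve $ml^n=1$ for only finitely many $n$, which we may ignore.

For any other $n$, the boundary character is constant on each component $\mathcal K$ of irreducible $SU(2)$ characters of $Y_n$. Thus $\mathcal K$ is a component of a fibre of the restriction map from characters of $M$ to characters of $\partial M$.

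If $\alpha$ is nontrivial on $\partial M$, the torus and the solid torus are acyclic, so
$$H^1(Y_n;\mathbb C^2_\alpha)=H^1(M;\mathbb C^2_\alpha).\tag{7}$$
Otherwise the left side is the subspace of the right side on which $z(\text{meridian})+n\,z(\text{longitude})=0$. In both cases its real dimension is a semialgebraic function of $(\alpha,n)$, and is at most $8g$.

Hence $\mathcal K$ is a union of boundedly many connected semialgebraic pieces on which this dimension is constant. There is no spectral flow within a piece. If one piece meets the closure of another, the spectral flow between them is at most $8g$ in absolute value. So $SF_\perp$ between any two points of $\mathcal K$ is bounded independently of $n$ and $\mathcal K$.

For fixed $n$ and small $p$, compactness shows that the spectral flow from each perturbed reducible to some nearby flat connection is at most $8g$ in absolute value. All terms of $\tau''$ are therefore uniformly bounded. ∎

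## 7. The exact formula

Let $K\subset S^3$, and keep the perturbation family of §6. Let $\overline{\mathcal C}_p$ be the closure of $\mathcal C_p$ in the compact space $(Q\times T)/T$. At each point of its frontier $x$ is reducible, so some diagonal entry $l_k$ equals $1$.

A *bifurcation point* is a limit $(q,m)$ of points of $\mathcal C_{p_i}$, with $p_i\to0$, at which $x$ is reducible. It is a representation of $\pi_1M$.

**Lemma 7.1.** *Let $\rho$ be a bifurcation point.*

1. *Its meridian holonomy is not $1$.*
2. *If $l\ne1$ and $m_k=l_k=1$, then $\rho=\alpha\oplus1$, where $\alpha$ is an irreducible $SU(2)$ representation with $H^1(M;\mathbb C^2_\alpha)\neq0$.*
3. *If $Y_n$ satisfies $(**)$, then $ml^n\ne1$.*

*Proof.* Consider the equivariant equation $i_-^pq=m(i_+^pq)m^{-1}$ on $Q\times G$.

(1) If $m=1$, then $\rho$ is trivial. Since $V_+-V_-$ is invertible, the equation has a unique solution $q$ near the trivial one for each $(m,p)$ near $(1,0)$. The trivial $q$ is always a solution. So there are no irreducible solutions nearby.

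(2) The longitude acts trivially on a one-dimensional summand of $x$. Since $l\neq1$, that summand is the $k$th coordinate line. It is also preserved by $m$, hence by $i_-q$, and hence by $q$, because $\pi_1\Sigma\to\pi_1H$ is onto. The resulting character of $\pi_1M$ is trivial since $m_k=1$. So $\rho=\alpha\oplus1$, and $\alpha$ is irreducible since it does not kill the longitude.

Split a slice at $\rho$ into the part fixed by the stabilizer $U(1)$ and its normal part. The normal component of the equation vanishes on the fixed part. Its linearization in the normal directions has kernel $H^1(M;\mathbb C^2_\alpha)$. If this were zero, all nearby solutions for small $p$ would lie in the fixed part, and so be reducible.

(3) Suppose $ml^n=1$. Then $l\ne1$ by (1), and $l_k=1$ forces $m_k=1$. Now (2) and (7) contradict $(**)$. ∎

**Proof of Theorem C.** A definable 2-chain $S$ in $T$ has an integer multiplicity $S(t)$ away from a set of dimension one. This function is constant if $\partial S=0$, and its mean is $\int_Sdt$.

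*Step 1: the boundary.* Fix a generic $p$. Triangulate $\overline{\mathcal C}_p$ compatibly with its frontier and with the sets $\{l_k=1\}$. The orientation of $\mathcal C_p$ gives a 2-chain. Its boundary is a 1-cycle $\sum_\gamma w_\gamma\gamma$, where the $\gamma$ are edges in the frontier.

Let $\Theta_n$ be the image of this 2-chain under $ml^n$. By (4), Lemma 3.2 and Proposition 4.1, its mean is $6A_3n^2$ plus an affine function of $n$.

Let $\beta_k(\eta)\in T$ have entries $1,e^{2\pi i\eta},e^{-2\pi i\eta}$ in places $k,k+1,k+2$ modulo 3. On each edge $\gamma$ we can write $l=\beta_k(\eta)$, with $k$ fixed and $\eta:\gamma\to[0,1]$ continuous. We take $\eta=0$ if $l=1$ along the edge. Otherwise $0<\eta<1$ on its interior.

*Step 2: sweeping out the boundary.* Let $S_n$ be the sum, with weights $w_\gamma$, of the 2-chains
$$[0,n]\times\gamma\to T,\qquad(s,z)\mapsto m(z)\,\beta_k(s\eta(z)).$$
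The interval is oriented from $0$ to $n$. The faces $s=n$ and $s=0$ contribute $\partial\Theta_n-\partial\Theta_0$ to $\partial S_n$.

At a vertex with $l\ne1$, the values of $k$ and $\eta$ are the same for all adjacent edges. The side faces there cancel, because $\sum w_\gamma\gamma$ is a cycle. At a vertex with $l=1$, each side face is constant or is a fixed circle traversed $n$ times.

Consequently $E_n=\Theta_n-\Theta_0-S_n$ satisfies $\partial E_n=n\,\partial E_1$. So $E_n-nE_1$ has constant multiplicity. The mean of $S_n$ is proportional to $n$, so this constant is $6A_3(n^2-n)$. For almost every $t$ and all $n$ we get
$$\Theta_n(t)=\Theta_0(t)+6A_3(n^2-n)+nE_1(t)+S_n(t).$$

The $k$th entry is constant along each path $s\mapsto m\beta_k(s\eta)$. So only the finitely many points $z$ of the edges with $m_k(z)=t_k$ contribute to $S_n(t)$. At such a point write $m_{k+1}(z)/t_{k+1}=e^{2\pi i\xi}$ with $\xi\in[0,1)$. Its contribution is $\pm w_\gamma\lfloor\xi+n\eta\rfloor$, with a sign independent of $n$. Thus there are integers $b',c',w_z$ such that, for all $n$,
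$$\Theta_n(t)=6A_3n^2+b'n+c'+\sum_zw_z\lfloor\xi_z+n\eta_z\rfloor .\tag{8}$$
The number of points $z$ and the weights $w_z$ are bounded independently of $p$ and $t$, because the pairs $(\overline{\mathcal C}_p,\mathcal C_p)$ form a definable family.

*Step 3: removing the perturbation.* Let $(p_i,t_i)\to(0,1)$ through values for which (8) holds. Pass to a subsequence on which the number of points, their indices $k$ and their weights are constant, and on which $z$, $\xi_z$ and $\eta_z$ converge. The limits are bifurcation points with $m=\beta_k(\xi_j)$ and $l=\beta_k(\eta_j)$.

Suppose $Y_n$ satisfies $(**)$. By Lemma 7.1(3), the map $ml^n:\mathcal C_p\to T$ is proper over a fixed neighbourhood of $1$ for all small $p$. By Lemma 3.2, equation (6) and the vanishing of $\tau''$ under $(**)$,
$$\Theta_n(t_i)=6\nu(n,p_i)=6\tau(Y_n)\quad\text{for large }i.$$
Lemma 7.1(3) also shows that $\xi_j+n\eta_j\notin\mathbb Z$. So the floors in (8) equal their limiting values for large $i$.

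It follows that
$$6\tau(Y_n)-6A_3n^2-\sum_j w_{z_j}\lfloor\xi_j+n\eta_j\rfloor$$
agrees with an integral affine function on every finite set of such $n$, and hence on all of them. Terms with $\eta_j\in\{0,1\}$ are affine in $n$ and can be absorbed. The remaining terms come from representations $\alpha_j$ of the required kind, by Lemma 7.1(2). Divide by 6. ∎

**Proof of Corollary D.** Let $\alpha$ be an irreducible $SU(2)$ representation of the figure-eight knot group, and let $x$ be the trace of its meridian. The Reidemeister torsion of the exterior with coefficients $\mathbb C^2_\alpha$ is $2-2x$ [Ki], so $H^1(M;\mathbb C^2_\alpha)\neq0$ only when $x=1$.

The A-polynomial [CCGLS] shows that the longitude has trace $x^4-5x^2+2$. At $x=1$ the longitude therefore maps to $-1$, while the meridian has order 6. Such a representation extends over no $Y_n$. By (7), every $Y_n$ satisfies $(**)$.

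In Theorem C every $\eta_j$ is $\frac12$ modulo integers. Since $c_2=-1$ and $c_4=0$,
$$\tau(Y_n)=3n^2+B'n+C'+D'(-1)^n$$
for some constants $B',C',D'$. The knot is amphichiral and $\tau$ is independent of orientation [BHK1], so $B'=0$. Finally $\tau(Y_0)=\tau(S^3)=0$, and $\tau(Y_1)=\tau(\Sigma(2,3,7))=4$ by the table in [BHK1]. Hence $C'=\frac12$ and $D'=-\frac12$. ∎

## References

- [AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. R. Soc. A 308 (1983).
- [AM] S. Akbulut, J. McCarthy, *Casson's invariant for oriented homology 3-spheres*, Princeton, 1990.
- [Bai] S. Bai, *A symplectic formula of generalized Casson invariants*, arXiv:2102.03665.
- [BH] H. Boden, C. Herald, *The SU(3) Casson invariant for integral homology 3-spheres*, J. Differential Geom. 50 (1998).
- [BHK1] H. Boden, C. Herald, P. Kirk, *An integer valued SU(3) Casson invariant*, arXiv:math/0008085.
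- [BHK2] H. Boden, C. Herald, P. Kirk, *The integer valued SU(3) Casson invariant for Brieskorn spheres*, arXiv:math/0311173.
- [Bi] J. Birman, *On the equivalence of Heegaard splittings of closed, orientable 3-manifolds*, Ann. of Math. Studies 84 (1975).
- [BN] H. Boden, A. Nicas, *Universal formulae for SU(n) Casson invariants of knots*, Trans. AMS 352 (2000).
- [BR] I. Biswas, N. Raghavendra, *Canonical generators of the cohomology of moduli of parabolic bundles on curves*, arXiv:alg-geom/9407003.
- [BZ] S. Bai, B. Zhang, *Equivariant Cerf theory and perturbative SU(n) Casson invariants*, arXiv:2009.01118.
- [CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen, *Plane curves associated to character varieties of 3-manifolds*, Invent. Math. 118 (1994).
- [CDX] L. Culler, A. Daemi, Y. Xie, *Surgery, polygons and SU(N)-Floer homology*, arXiv:1712.09910.
- [CLM] S. Cappell, R. Lee, E. Miller, *A perturbative SU(3) Casson invariant*, Comment. Math. Helv. 77 (2002).
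- [Da] H. Davenport, *On a principle of Lipschitz*, J. London Math. Soc. 26 (1951).
- [Du] A. Durfee, *Neighborhoods of algebraic sets*, Trans. AMS 276 (1983).
- [Fr] C. Frohman, *Unitary representations of knot groups*, Topology 32 (1993).
- [FN] C. Frohman, A. Nicas, *An intersection homology invariant for knots in a rational homology 3-sphere*, Topology 33 (1994).
- [He] C. Herald, *Legendrian cobordism and Chern–Simons theory on 3-manifolds with boundary*, Comm. Anal. Geom. 2 (1994).
- [Ho] Y. Holla, *Poincaré polynomial of the moduli spaces of parabolic bundles*, arXiv:math/9902002.
- [Jef] L. Jeffrey, *Extended moduli spaces of flat connections on Riemann surfaces*, Math. Ann. 298 (1994).
- [Ki] T. Kitano, *Reidemeister torsion of the figure-eight knot exterior for SL(2;C)-representations*, Osaka J. Math. 31 (1994).
- [Loi] T. L. Loi, *Verdier and strict Thom stratifications in o-minimal structures*, Illinois J. Math. 42 (1998).
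- [MS] V. Mehta, C. Seshadri, *Moduli of vector bundles on curves with parabolic structures*, Math. Ann. 248 (1980).
- [Ni] N. Nitsure, *Cohomology of the moduli of parabolic vector bundles*, Proc. Indian Acad. Sci. Math. Sci. 95 (1986).
- [Pr] C. Procesi, *The invariant theory of n×n matrices*, Adv. Math. 19 (1976).
- [Sch] G. Schwarz, *Smooth functions invariant under the action of a compact Lie group*, Topology 14 (1975).
- [Ta] C. Taubes, *Casson's invariant and gauge theory*, J. Differential Geom. 31 (1990).
- [vdD] L. van den Dries, *Tame topology and o-minimal structures*, Cambridge, 1998.
- [Za] D. Zagier, *Elementary aspects of the Verlinde formula and of the Harder–Narasimhan–Atiyah–Bott formula*, Israel Math. Conf. Proc. 9 (1996).
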